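\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Growing index shifts on the Heisenberg group]{Growing index shifts between Dirichlet and Neumann eigenvalues on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the sub-Laplacian on a domain in $\Hn$, $n\ge2$, we prove that the $(j+m)$-th Neumann eigenvalue is below the $j$-th Dirichlet eigenvalue for all $m$ up to a power of $j$, uniformly in the domain. For large $n$ the shift is exponentially large in $n$ for every $j$. For all $n\ge1$ we obtain a universal gap in the inequality with shift one, and an unbounded shift on every bounded domain. The method also proves the Levine--Weinberger inequality for non-convex Euclidean domains of large dimension.
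\end{abstract}

\maketitle

\section{Introduction and main results}

How many Neumann eigenvalues of a domain lie below its $j$-th Dirichlet eigenvalue? For the Laplacian in $\R^d$, $d\ge2$, there are at least $j+1$, by the theorem of Friedlander \cite{Fri} and Filonov \cite{Fi1}. For convex domains Payne \cite{Pay} and Levine and Weinberger \cite{LW} raised the index shift from $1$ to $d$, and convexity is conjectured to be superfluous. In the plane this is known for simply connected Lipschitz domains \cite{Ro} and for $j=1$ \cite{TZ}. Much larger shifts are expected. From a result of Safarov and Filonov \cite{SF}, Freitas and Gama \cite{FG} deduced a shift $c_\Omega j^{1-3/d}$ on Lipschitz domains, and they conjectured a shift $c_dj^{1-1/d}$ on all domains. Filonov \cite{Fi2} recently obtained a shift $c(e/2)^d$ if $j=1$ or if the domain is convex, and he conjectured an exponential shift without these restrictions.

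Less is known on the Heisenberg group. After a partial result of Hansson \cite{Han}, Frank and Laptev \cite{FL} proved the strict inequality with shift one for all domains. Frank, Helffer and Laptev \cite{FHL} extended it to Carnot groups and asked for a shift of two or more, possibly under geometric or topological assumptions. We know of no such result on the Heisenberg group. The purpose of this paper is to prove large shifts without assumptions of this kind.

We write points of $\Hn$ as $(z,t)$ with $z=(x,y)\in\R^{2n}$ and put
$$
X_l=\partial_{x_l}+2y_l\partial_t,\qquad Y_l=\partial_{y_l}-2x_l\partial_t,\qquad L=-\sum_{l=1}^n(X_l^2+Y_l^2).
$$
Let $\nabla_H=(X_1,Y_1,\dots,X_n,Y_n)$. For a domain $\Omega\subset\Hn$, let $S^1(\Omega)$ be the space of $u\in L_2(\Omega)$ with $\nabla_Hu\in L_2(\Omega)$, and let $S^1_0(\Omega)$ be the closure of $C_0^\infty(\Omega)$ in it. As in \cite{FL}, we always assume that $|\Omega|<\infty$ and that the embedding $S^1(\Omega)\subset L_2(\Omega)$ is compact. The eigenvalues of the form $\int_\Omega|\nabla_Hu|^2$ on $S^1_0(\Omega)$ and on $S^1(\Omega)$ are denoted by $\lambda_j^D$ and $\lambda_j^N$, respectively, and
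$$
m_j(\Omega):=\#\{i:\ \lambda_i^N<\lambda_j^D\}-j .
$$
Thus $\lambda^N_{j+m}<\lambda_j^D$ if and only if $m\le m_j(\Omega)$, and the theorem of \cite{FL} says that $m_j(\Omega)\ge1$. Throughout, $c,C$ denote positive absolute constants and $c_n,C_n$ positive constants depending only on $n$. Their values may change from line to line. Our main result is

\begin{theorem}\label{main}
Let $\Omega\subset\Hn$ be as above and let $j\in\N$.
\begin{enumerate}
\item If $n\ge2$, then $m_j(\Omega)\ge c_n\,j^{\alpha_n}$ with $\alpha_n=\max\{10^{-3},1-6/n\}$.
\item If $n\ge7$, then
$$
m_j(\Omega)\ge c\,n^{-C}\max\big\{j,(e/2)^{2n}\big\}^{1-6/n}.
$$
\end{enumerate}
In particular, there is an $n_0$ such that $\lambda^N_{j+2n+1}<\lambda^D_j$ for all $n\ge n_0$, all $\Omega\subset\Hn$ and all $j\in\N$.
\end{theorem}

Our second result includes the case $n=1$.

\begin{theorem}\label{alln}
Let $n\ge1$, let $\Omega\subset\Hn$ be as above and let $j\in\N$.
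\begin{enumerate}
\item One has $\lambda_{j+1}^N\le\big(1-c_n\,j^{-2-1/n}\big)\lambda_j^D$.
\item If $\Omega$ is bounded, then $m_j(\Omega)\ge c_\Omega\,j^{(n-1)/(n+1)}\log j$, with $c_\Omega>0$ independent of $j$.
\end{enumerate}
\end{theorem}

The Euclidean version of Theorem \ref{main}, given in Subsection \ref{sec:eucl}, proves the conjecture of \cite{Fi2} and, in large dimensions, the Levine--Weinberger inequality for arbitrary domains.

\begin{remark}
By analogy with \cite{FG} we expect that $m_j(\Omega)\ge\max\{2,c_nj^{1-1/(2n+2)}\}$ for all $n$, $\Omega$ and $j$. We do not prove this. For small $n\ge2$ we obtain the shift two only beyond an index depending on $n$. For $n=1$ we obtain it only for bounded $\Omega$ and beyond an index depending on $\Omega$. We have not computed $n_0$.
\end{remark}

Let us describe how the proof relates to earlier ones. Following \cite{Fi1}, one adds solutions of $Lv=\lambda v$ to the Dirichlet eigenfunctions. As in \cite{SF,Fi2}, one looks for a large space of solutions on which $\int_\Omega(|\nabla_Hv|^2-\lambda|v|^2)$ is negative. The averaging lemma of \cite{FL} says that this form has trace zero on each Landau level. We replace the uniform average by one whose density is superharmonic in the mean over $\Omega$. The trace is then negative, and its ratio to the norm of the form bounds the number of negative directions from below.

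The main difficulty is that the Landau levels at a fixed energy provide only a discrete set of frequencies in $t$. The corresponding solutions do not decay in $t$, and the norm of the form is not under control. We therefore use levels whose energy is slightly too low. The resulting error is absorbed by a deformation of the Dirichlet eigenfunctions, with the help of an uncertainty principle (Lemma \ref{uncert}).

\section{Proof of Theorem \ref{main}}

After a dilation $(z,t)\mapsto(Rz,R^2t)$ we may assume that $\lambda_j^D=1$. Let $\mathcal D$ be the span of the Dirichlet eigenfunctions with eigenvalue $\le1$ and put
$$
N:=\dim\mathcal D\ge j,\qquad m:=\#\{i:\lambda_i^N<1\}-N,\qquad q[u]:=\int_\Omega\big(|\nabla_Hu|^2-|u|^2\big).
$$
Then $m\le m_j(\Omega)$, and $m\ge1$ by \cite{FL}. We write $\chi=\one_\Omega$, $\Omega_z=\{t:(z,t)\in\Omega\}$ and $\rho(z)=|\Omega_z|$. Let $G_s$ be the heat kernel of the Laplacian $\Delta$ in $\R^{2n}$ and let $\rho_s=G_s*\rho$. Since $|z+y|^2\le2|z|^2+2|y|^2$,
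\begin{equation}\label{eq:harnack}
\rho_n(z+y)\ge2^{-n}e^{-|y|^2/2n}\rho_{n/2}(z).
\end{equation}

\subsection{Landau levels}

We recall some standard formulas; see, e.g., \cite{Th}. The Fourier transform in $t$ decomposes $L$ into Landau operators $H_\tau$ in $L_2(\R^{2n})$ with field strength $B=4|\tau|$. Their eigenvalues are $E=B(2k+n)$, $k\ge0$. We call a pair $(\tau,k)$ with $\tau>0$ a \emph{level} and denote its spectral projection by $P$. One has
$$
P(z,z)=\nu:=\binom{k+n-1}{k}\Big(\frac B{2\pi}\Big)^n,\qquad |P(z,z')|^2=\nu\,\kappa(z-z'),
$$
where, in terms of Laguerre polynomials,
\begin{equation}\label{eq:kappa}
\kappa(z)=\nu\,e^{-r}\big(\mathrm L_k^{(n-1)}(r)/\mathrm L_k^{(n-1)}(0)\big)^2,\qquad r=B|z|^2/2 .
\end{equation}
This is a probability density with $\kappa\le\nu$ and second moment $2E/B^2$. Mehler's formula gives
\begin{equation}\label{eq:mehler}
|e^{-sH_\tau}(z,z')|\le\Big(\frac{Bs}{\sinh Bs}\Big)^nG_s(z-z'),\qquad |e^{-isH_\tau}(z,z')|=\Big(\frac{B}{4\pi|\sin Bs|}\Big)^n ,
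\end{equation}
with equality in the first formula if $z=z'$. Let $I_n=\int_0^\infty(r/\sinh r)^n\,dr$, so that $cn^{-1/2}\le I_n\le\pi^2/4$. Integrating in $\tau$ we see that the kernel of $e^{-sL}$ equals $p_s:=I_n(4\pi s)^{-n-1}$ on the diagonal and is bounded by $p_se^{-|z-z'|^2/4s}$. Hence
\begin{equation}\label{eq:weyl}
\Tr\chi\one_{[0,E]}(L)\chi=WE^{n+1},\qquad W:=w_n|\Omega|,\qquad w_n:=\frac{I_n}{(4\pi)^{n+1}(n+1)!}.
\end{equation}
Note that $w_n\ge(Cn)^{-n}$.

A \emph{state} in a level is an operator $\gamma$ with $0\le\gamma\le P$. Its \emph{density} is the smooth function $a(z)=\gamma(z,z)\le\nu$. If $U$ is in the range of $P$, then $v=e^{i\tau t}U$ satisfies $Lv=Ev$, and so $|\nabla_Hv|^2=\frac12\Delta|U|^2+E|U|^2$. Therefore, if $(e_i)$ is an orthonormal basis and $v_i=e^{i\tau t}\gamma^{1/2}e_i$, then
\begin{equation}\label{eq:sum}
\sum_i|v_i|^2=a,\qquad\sum_i|\nabla_Hv_i|^2=\tfrac12\Delta a+Ea .
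\end{equation}
For $\gamma=P$ the second sum equals $E\nu$, which is the averaging lemma of \cite{FL}. It follows that $|\nabla_H(e^{i\tau t}U)|\le\sqrt{E\nu}\,\|U\|$. Taking $U=P(\cdot,0)$ we see that $|U|$ is Lipschitz with constant $\sqrt E\,\nu$, and thus
\begin{equation}\label{eq:lower}
\kappa(z)\ge\nu/4\qquad\text{if } |z|\le1/2 \text{ and } E\le1 .
\end{equation}

\subsection{States of negative energy}

If a fixed proportion of the Weyl term $W$ is accounted for by Dirichlet eigenvalues, the uniform average can be improved.

\begin{proposition}\label{states}
Assume that $N\ge\eta W$ for some $0<\eta\le1$, and let $\theta=c\eta n^{-1/2}$ with $c$ small enough. Then every level with $E\le1$ contains a state, depending measurably on $\tau$, whose density satisfies
$$
-\int\rho\,\Delta a\,dz\ge\frac{c\theta}{n}\Big(\frac{\nu\theta^2}{|\Omega|}\Big)^{1/n}\nu|\Omega| .
$$
\end{proposition}

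For the proof, and for later use, we need some information about the volume. Part (2) below is Kr\"oger's bound \cite{Kr} in the present setting. The Sobolev inequality is used as in \cite{FH}, and the combination of Kr\"oger's bound with a Faber--Krahn inequality is taken from \cite{Fi2}.

\begin{lemma}\label{volume}
\begin{enumerate}
\item $W\ge cn^{-1/2}\max\{N,(e/2)^{2n}\}$. In particular, $W\ge c$.
\item $\#\{i:\lambda_i^N<E\}\ge WE^{n+1}/(n+2)$ for all $E>0$.
\item Under the assumption of Proposition \ref{states}, there are at most $M:=(Cn)^n|\Omega|/\theta$ points $z_i\in\R^{2n}$ such that the balls of radius $1/2$ around them cover a set $\omega_1$ with $\int_{\omega_1}\rho\ge\theta|\Omega|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi_1,\dots,\phi_N$ be orthonormal eigenfunctions spanning $\mathcal D$. The Dirichlet heat kernel is dominated by that of $L$, so
$$
\sum_i|\phi_i(z,t)|^2\le e^n\int_\Omega e^{-nL/2}(z,t;z',t')^2\,dz'dt'\le e^np_n\min\{1,2^n\rho_{n/2}(z)\}.
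$$
For the second entry of the minimum we used the Gaussian bound and $p_{n/2}^2(2\pi n)^n\le2^np_n$. Since $e^np_n\le C_1\sqrt n\,w_n$ by Stirling's formula,
\begin{equation}\label{eq:thick}
N\le C_1\sqrt n\,w_n\int\rho\,\min\{1,2^n\rho_{n/2}\}\,dz\le C_1\sqrt n\,W .
\end{equation}
The sharp Sobolev inequality of Jerison and Lee \cite{JL} (see \cite{FLi} for the normalization) states that
$$
\|\nabla_Hu\|_2^2\ge S_n\|u\|_{2+2/n}^2,\qquad S_n=4\pi n^2(4^nn!)^{-1/(n+1)}.
$$
By H\"older's inequality, $1\ge\lambda_1^D\ge S_n|\Omega|^{-1/(n+1)}$. Thus
$$
W\ge w_nS_n^{n+1}=\frac{I_n\,n^{2n+2}}{4^n\,n!\,(n+1)!}\ge cn^{-1/2}(e/2)^{2n},
$$
which completes the proof of (1).

For (2) let $\Pi=\one_{[0,E]}(L)$ and consider the form $f\mapsto\int_\Omega(|\nabla_H\Pi f|^2-E|\Pi f|^2)$ on $L_2(\Hn)$. It is bounded below by $-E\|f\|^2$. By \eqref{eq:sum} with $\gamma=P$ and \eqref{eq:weyl}, its trace is
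$$
W\int_0^E(s-E)(n+1)s^n\,ds=-\frac{WE^{n+2}}{n+2}.
$$
So it has at least $WE^{n+1}/(n+2)$ negative eigenvalues, and the variational principle gives (2).

For (3) let $\theta\le\eta/(2C_1\sqrt n)$ and $\omega_1=\{\rho_{n/2}\ge2^{-n}\theta\}$. By \eqref{eq:thick}, $2\theta|\Omega|\le\int_{\omega_1}\rho+\theta|\Omega|$. Let $\{z_i\}$ be a maximal $\frac12$-separated subset of $\omega_1$. The balls of radius $1/4$ around the $z_i$ are disjoint and have volume $(\pi/16)^n/n!$. On each of them $\rho_n\ge4^{-n}\theta/2$ by \eqref{eq:harnack}. Since $\int\rho_n=|\Omega|$, there are at most $M$ of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{states}]
Let $Q$ be the projection onto the span of the functions $P(\cdot,z_i)$ and let $b$ be its density. Then $\int b\le M$. Moreover $b(z)\ge\kappa(z-z_i)$ for every $i$, so $b\ge\nu/4$ on $\omega_1$ by \eqref{eq:lower}. The magnetic translations $T_y$ are unitary, commute with $P$ and satisfy $|T_yU|=|U|(\cdot-y)$. Hence, for $\sigma>0$,
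$$
\gamma=\frac1\sigma\int_0^\sigma\!\!\int_{\R^{2n}}G_s(y)\,T_yQT_y^*\,dy\,ds
$$
is a state with density $a=\sigma^{-1}\int_0^\sigma G_s*b\,ds$. By the heat equation,
\begin{equation}\label{eq:heat}
-\int\rho\,\Delta a=\frac1\sigma\int(\rho-\rho_\sigma)\,b\ge\frac{|\Omega|}\sigma\Big(\frac{\nu\theta}4-\frac{M}{(4\pi\sigma)^n}\Big).
\end{equation}
It remains to choose $(4\pi\sigma)^n=8M/(\nu\theta)$.
\end{proof}

\subsection{From traces to eigenvalues}

We extend functions $\phi\in S_0^1(\Omega)$ by zero and put
$$
\|\phi\|_*:=\|(L-1)(L+1)^{-1/2}\phi\|,\qquad\tilde\phi:=(L-1)(L+1)^{-1}\phi .
$$
Since $L$ has no eigenvalues, $\|\cdot\|_*$ is a norm. By the spectral theorem,
\begin{equation}\label{eq:offshell}
\|\one_{\{|L-1|\ge r\}}\phi\|^2\le3r^{-2}\|\phi\|_*^2\qquad\text{for } 0<r\le1.
\end{equation}
As $\phi$ and $\nabla_H\phi$ vanish outside $\Omega$, we have $q(\phi,\tilde\phi)=\|\phi\|_*^2$. Moreover, $\|\tilde\phi\|_{S^1(\Omega)}\le\|\phi\|_*$. For $\phi\in\mathcal D$, $v\in S^1(\Omega)$ and $0<\beta\le1/2$ we expand the square and use $q[\phi]\le0$ and
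$$
2\beta|q(\tilde\phi,v)|\le\tfrac\beta2\|\phi\|_*^2+2\beta\|v\|_{S^1(\Omega)}^2 .
$$
This gives
\begin{equation}\label{eq:deform}
q[\phi-\beta\tilde\phi+v]\le-\beta\|\phi\|_*^2+2\re q(\phi,v)+q[v]+2\beta\|v\|^2_{S^1(\Omega)}.
\end{equation}
The first term on the right allows us to use functions $v$ that are only approximate solutions.

\begin{lemma}\label{count}
Let $V:\mathcal K\to S^1(\Omega)$ and $K:\mathcal K\to\mathcal K'$ be Hilbert--Schmidt operators between Hilbert spaces such that
$$
|q(\phi,Vf)|\le\|\phi\|_*\|Kf\|\qquad\text{for all }\phi\in\mathcal D,\ f\in\mathcal K .
$$
Then, for $0<\beta\le1/2$ and any orthonormal basis $(e_i)$ of $\mathcal K$,
$$
m\,\|V\|^2_{\mathcal K\to L_2(\Omega)}\ge-\sum_i\Big(q[Ve_i]+2\beta\|Ve_i\|^2_{S^1(\Omega)}+\frac2\beta\|Ke_i\|^2\Big).
$$
If all $Vf$ solve $Lv=v$ in $\Omega$, then $m\|V\|^2_{\mathcal K\to L_2(\Omega)}\ge-\sum_iq[Ve_i]$.
\end{lemma}

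\begin{proof}
The form
$$
\mathcal T[f]=q[Vf]+2\beta\|Vf\|^2_{S^1(\Omega)}+2\beta^{-1}\|Kf\|^2
$$
is trace class and bounded below by $-\|V\|^2_{\mathcal K\to L_2(\Omega)}\|f\|^2$. It therefore suffices to show that its negative spectral subspace $F$ has dimension at most $m$. By \eqref{eq:deform},
$$
q[\phi-\beta\tilde\phi+Vf]\le-\tfrac\beta2\|\phi\|_*^2+\mathcal T[f]<0\qquad\text{for } 0\ne(\phi,f)\in\mathcal D\times F .
$$
So the map $(\phi,f)\mapsto\phi-\beta\tilde\phi+Vf$ is injective on $\mathcal D\times F$, and the variational principle gives $N+\dim F\le N+m$. For exact solutions $q(\phi,Vf)=0$, so we can take $K=0$ and let $\beta\to0$.
\end{proof}

\subsection{Detuned Landau levels}

Put
$$
\ell:=C_0n^2W^{2/(2n+1)},
$$
where $C_0$ is a large absolute constant. Since $W\ge c$, we may assume that $\ell\ge4n^2$. For $0<\epsilon\le1/(2\ell)$ we consider the levels with
\begin{equation}\label{eq:levels}
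\ell\le2k+n\le2\ell,\qquad1-\epsilon\le E\le1,
\end{equation}
and denote the set of the corresponding $\tau$ by $\mathcal I_\epsilon$. For each $k$ these $\tau$ form an interval of length $\epsilon/(4(2k+n))$, and the intervals are disjoint. Hence $\tau\in\mathcal I_\epsilon$ determines $k$, and
$$
\mathcal I_\epsilon\subset(0,1/(4\ell)],\qquad\epsilon/32\le|\mathcal I_\epsilon|\le\epsilon .
$$
From $k^{n-1}\le(k+1)\cdots(k+n-1)\le(k+n/2)^{n-1}$ and $\ell\ge4n^2$ we find for these levels
\begin{equation}\label{eq:nu}
\nu_*/4\le\nu\le2\nu_*,\qquad\nu_*:=\frac1{\ell\,(4\pi)^n(n-1)!}\ge\frac{w_n}{\ell}.
\end{equation}

\begin{proposition}\label{detuned}
Let $0<\delta\le1$, $\Lambda>0$ and $\epsilon=c_0\delta^2/(\ell\log\ell)$, where $c_0$ is a small absolute constant. Let $\gamma_\tau$, $\tau\in\mathcal I_\epsilon$, be a measurable family of states in the levels \eqref{eq:levels}. Assume that, for some function $a^*$ independent of $\tau$, their densities satisfy
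$$
a_\tau\le a^*,\qquad\int\rho\,a^*\le\Lambda,\qquad-\int\rho\,\Delta a_\tau\ge\delta\Lambda .
$$
Then the operator $\gamma=\int^\oplus_{\mathcal I_\epsilon}\gamma_\tau\,d\tau$ in $L_2(\Hn)$ satisfies $m\,\|\chi\gamma\chi\|\ge c\,\epsilon\delta\Lambda$.
\end{proposition}

The proof rests on the following lemma. Its first step is a variant of the Hilbert--Schmidt argument for uncertainty principles in \cite{AB,DS}.

\begin{lemma}\label{uncert}
There is a measurable family of orthogonal projections $\Theta_z$ in $L_2(\R)$ with $\rank\Theta_z\le C\ell^{-1}(\log\ell)\rho(z)$ and the following property. Let $\Theta=\int^\oplus\Theta_z\,dz$ and $\Pi=\one_{\{|D_t|\le1/(4\ell)\}}$, where $D_t=-i\partial_t$. Then for all $\phi\in S^1_0(\Omega)$ and all $g\in L_2(\Hn)$ with $\Pi g=g$,
$$
|(\phi,g)|\le C\ell\,\|\phi\|_*\big(\|\Theta g\|^2+\|\chi g\|^2\big)^{1/2}.
$$
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\Sigma$ be the set of $\tau\ne0$ for which $H_\tau$ has an eigenvalue within distance $1/\ell$ of $1$. The indices $k$ with $2k+n\le\ell$ contribute a set of measure at most $\sum1/(\ell(2k+n))$. The other indices contribute a subset of $\{|\tau|\le1/(2\ell)\}$. Thus $|\Sigma|\le C\ell^{-1}\log\ell$.

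The operator $\one_{\Omega_z}\one_\Sigma(D_t)\one_{\Omega_z}$ in $L_2(\Omega_z)$ has trace $|\Sigma|\rho(z)/2\pi$. Its spectral subspace $\mathcal E_z$ for the interval $(1/2,1]$ therefore has dimension at most $|\Sigma|\rho(z)/\pi$. In particular, $\mathcal E_z$ is trivial outside $\omega:=\{\rho\ge\pi/|\Sigma|\}$. We write $\phi=\phi'+\phi''$, where $\phi'(z,\cdot)$ is the orthogonal projection of $\phi(z,\cdot)$ onto $\mathcal E_z$. Then, by \eqref{eq:offshell},
\begin{equation}\label{eq:step1}
\tfrac12\|\phi''\|^2\le\big(\phi,(1-\one_\Sigma(D_t))\phi\big)\le3\ell^2\|\phi\|_*^2 ,
\end{equation}
and $\phi=\phi''$ for $z\notin\omega$.

\emph{Step 2.} Since $|\Omega|\le(Cn)^nW$, we have for $C_0$ large enough
$$
|\omega|\le C\ell^{-1/2}|\Omega|\le\tfrac12(8\ell)^n .
$$
Let $0<|\tau|\le1/(4\ell)$ and $\mathcal U=e^{-i\ell(H_\tau-1)}$. As $B\ell\le1$, the kernel of $\mathcal U$ is bounded by $(8\ell)^{-n}$ according to \eqref{eq:mehler}. Hence $\|\one_\omega\,\mathcal U\,\one_\omega\|\le1/2$, and for $f\in L_2(\R^{2n})$,
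$$
\tfrac12\|\one_\omega f\|\le\|(1-\mathcal U)\one_\omega f\|\le\|(1-\mathcal U)f\|+2\|\one_{\omega^c}f\| .
$$
We apply this to the Fourier transform of $\phi$ in $t$, use
$$
|1-e^{-i\ell(E-1)}|\le2\ell\,|E-1|(E+1)^{-1/2}\qquad(E\ge0),
$$
and integrate over $\tau$. We obtain $\|\Pi\phi\|\le4\ell\|\phi\|_*+5\|\phi''\|$. Together with \eqref{eq:step1} this gives $\|\Pi\phi'\|\le C\ell\|\phi\|_*$.

\emph{Step 3.} Let $\Theta_z$ be the projection onto $\Pi\mathcal E_z$. Then
$$
(\phi,g)=(\Pi\phi',\Theta g)+(\phi'',\chi g),
$$
and the claim follows from Steps 1 and 2.
\end{proof}

\begin{proof}[Proof of Proposition \ref{detuned}]
We apply Lemma \ref{count} with $\mathcal K=L_2(\Hn)$ and $Vf=(\gamma^{1/2}f)|_\Omega$. Put $A=|\mathcal I_\epsilon|\Lambda/2\pi$, so that $\Tr\chi\gamma\chi\le A$. By \eqref{eq:sum} and $E\le1$,
$$
\sum_iq[Ve_i]=\frac1{2\pi}\int_{\mathcal I_\epsilon}\!\int\rho\,\big(\tfrac12\Delta a_\tau+(E-1)a_\tau\big)\,dz\,d\tau\le-\frac{\delta A}2 .
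$$
In particular, $\sum_i\|Ve_i\|^2_{S^1(\Omega)}\le2A$.

Next, $q(\phi,Vf)=(\phi,g)$ with $g=(L-1)\gamma^{1/2}f$. By Lemma \ref{uncert} we can take $Kf=C\ell\,(\Theta g,\chi g)$. If $(u_{z,i})$ is an orthonormal basis of the range of $\Theta_z$, then
$$
\Tr\Theta\gamma\Theta=\int\sum_i\int_{\mathcal I_\epsilon}|\hat u_{z,i}(\tau)|^2a_\tau(z)\,d\tau\,dz\le\int(\rank\Theta_z)\,a^*\,dz\le C\,\frac{\log\ell}{\ell}\,\Lambda .
$$
Since $(L-1)\gamma(L-1)\le\epsilon^2\gamma$ and $\epsilon/32\le|\mathcal I_\epsilon|\le1/\ell$, we conclude that
$$
\sum_i\|Ke_i\|^2\le C\epsilon^2\ell(\log\ell)\Lambda\le Cc_0\delta^2A .
$$
With $\beta=\delta/32$ and $c_0$ small, Lemma \ref{count} yields $m\|\chi\gamma\chi\|\ge\delta A/4$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

If $N<W/(2n+4)$, then $m\ge W/(2n+4)$ by Lemma \ref{volume}(2), and the theorem follows from Lemma \ref{volume}(1). We may therefore assume that Proposition \ref{states} applies with $\theta=cn^{-3/2}$.

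\begin{proof}[Proof of part (2)]
We use the states of Proposition \ref{states} in Proposition \ref{detuned}, with $a^*=2\nu_*$ and $\Lambda=2\nu_*|\Omega|\ge W/\ell$. By \eqref{eq:nu} we have $\nu/|\Omega|\ge(Cn)^{-2n}(\ell W)^{-1}$, so we can take $\delta=cn^{-C}(\ell W)^{-1/n}$. Since $\|\gamma\|\le1$,
$$
m\ge\frac{c\,\delta^3W}{\ell^2\log\ell}\ge cn^{-C}W^{1-5/n-4/n^2}\ge cn^{-C}W^{1-6/n}.
$$
Here we used $\log\ell\le n\ell^{1/n}$, $\ell\le Cn^2W^{1/n}$ and $W\ge c$. Now Lemma \ref{volume}(1) gives the assertion.
\end{proof}

\begin{proof}[Proof of part (1)]
In view of part (2) it suffices to show that $m\ge c_n|\Omega|^{1/1000}$ for $n\ge2$. We shall see that, if $m$ is small, then $\rho$ has a tall and narrow peak. We then use states concentrated at this peak. Let $h=\|\rho_{n/2}\|_\infty$.

\emph{Step 1. The lowest level.} Consider the level with $k=0$ and $E=1$, for which $B=1/n$ and $\kappa=G_{n/2}$. A function $U$ in this level satisfies $U=e^{n/2}e^{-nH_\tau/2}U$. Hence $|U|^2\le e^nG_{n/2}*|U|^2$ by \eqref{eq:mehler}, and so $\int\rho|U|^2\le e^nh\|U\|^2$. By Lemma \ref{count} and \eqref{eq:sum}, every state in this level satisfies
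\begin{equation}\label{eq:lll}
-\int\rho\,\Delta a\le2e^nmh .
\end{equation}
The state of Proposition \ref{states} gives
\begin{equation}\label{eq:tall}
mh\ge c_n|\Omega|^{1-1/n}\ge c_n|\Omega|^{1/2}.
\end{equation}
The state $P\one_{\{\Delta\rho_{n/2}<0\}}P$ has density $\nu\,G_{n/2}*\one_{\{\Delta\rho_{n/2}<0\}}$. So \eqref{eq:lll} shows that $f:=\max\{-\Delta\rho_{n/2},0\}$ satisfies $\|f\|_1\le C_nmh$. For $s\ge n$,
$$
\rho_s=-\int_{s-n/2}^\infty G_r*\Delta\rho_{n/2}\,dr\le\int_{s/2}^\infty G_r*f\,dr .
$$
Since $\|G_r\|_{5/2}\le C_nr^{-3n/5}$ and $n\ge2$, it follows that
\begin{equation}\label{eq:narrow}
\|\rho_s\|_{5/2}\le C_ns^{-1/5}mh\qquad\text{for } s\ge n .
\end{equation}

\emph{Step 2. A pointwise bound.} For the levels \eqref{eq:levels} we claim that
\begin{equation}\label{eq:J}
\kappa(z)\le C_n\nu_*J(z),\qquad J(z):=(1+|z|)^{4/3-2n}.
\end{equation}
Let $\mu=4k+2n$ and
$$
\mathcal L(r)=\Big(\frac{k!}{(k+n-1)!}\Big)^{1/2}r^{(n-1)/2}e^{-r/2}\,\mathrm L_k^{(n-1)}(r).
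$$
The classical estimates for Laguerre functions (\cite{Mu}, \cite[Lemma 1.5.3]{Th}) bound $|\mathcal L(r)|$ by $C_n(\mu r)^{-1/4}$ on $[1/\mu,\mu/2]$, by $C_n\mu^{-1/3}$ on $[\mu/2,3\mu/2]$ and by $C_ne^{-c_nr}$ for $r\ge3\mu/2$. Hence $|\mathcal L(r)|\le C_n(\mu r)^{-1/6}$ if $\mu r\ge1$. In \eqref{eq:kappa} we have $\mu r=E|z|^2$ and $\kappa\le C_n\nu(\mu r)^{1-n}\mathcal L(r)^2$. Together with $\kappa\le\nu$ this proves \eqref{eq:J}. Note that $J\in L_p(\R^{2n})$ for all $p>3/2$.

\emph{Step 3. States at the peak.} Choose $z_0$ with $\rho_{n/2}(z_0)\ge h/2$. By \eqref{eq:harnack}, $\rho_n\ge c_nh$ on the ball of radius $1/2$ around $z_0$. For $\sigma\ge1$ let
$$
\psi=\frac1\sigma\int_n^{n+\sigma}G_s(\cdot-z_0)\,ds,\qquad\bar\rho=\frac1\sigma\int_n^{n+\sigma}\rho_s\,ds .
$$
In the levels \eqref{eq:levels} we put
$$
U_{y,\tau}=\nu^{-1/2}P(\cdot,y),\qquad\gamma_\tau=\int\psi(y)\,|U_{y,\tau}\rangle\langle U_{y,\tau}|\,dy .
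$$
As $\psi$ is a probability density, $\gamma_\tau$ is a state. Its density is $a_\tau=\kappa*\psi\le a^*:=C_n\nu_*J*\psi$. By \eqref{eq:narrow} and H\"older's inequality,
$$
\int\rho\,a^*=C_n\nu_*(J*\bar\rho)(z_0)\le C_n\nu_*mh=:\Lambda .
$$
By \eqref{eq:lower}, \eqref{eq:narrow} and \eqref{eq:J},
$$
-\int\rho\,\Delta a_\tau=\frac{(\kappa*\rho_n)(z_0)-(\kappa*\rho_{n+\sigma})(z_0)}\sigma\ge\frac{\nu_*h}\sigma\big(c_n-C_n\sigma^{-1/5}m\big).
$$
Taking $\sigma=C_nm^5$ with a large constant, we can apply Proposition \ref{detuned} with $\delta=c_nm^{-6}$.

\emph{Step 4. The norm.} We have $\gamma=\int\psi(y)\Pi_y\,dy$, where $\Pi_y$ is the projection onto the functions
$$
v(z,t)=(2\pi)^{-1/2}\int_{\mathcal I_\epsilon}\alpha(\tau)e^{i\tau t}U_{y,\tau}(z)\,d\tau,\qquad\alpha\in L_2(\mathcal I_\epsilon).
$$
Let $\|v\|=\|\alpha\|=1$. By Plancherel's theorem, the Schwarz inequality and \eqref{eq:J},
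$$
\int_{\Omega_z}|v|^2\,dt\le C_n\nu_*J(z-y)\min\{1,\epsilon\rho(z)\}\le C_n\nu_*J(z-y)(\epsilon\rho(z))^{9/10}.
$$
We integrate in $z$, average in $y$ and use Jensen's inequality. Since $J\in L_{25/16}$, H\"older's inequality and \eqref{eq:narrow} give
$$
\|\chi\gamma\chi\|\le C_n\nu_*\int J(z)\big(\epsilon\bar\rho(z_0+z)\big)^{9/10}dz\le C_n\nu_*(\epsilon mh)^{9/10}.
$$
Proposition \ref{detuned} now reads $m(\epsilon mh)^{9/10}\ge c_nm^{-5}\epsilon h$, that is, $m^{69}\ge c_n\epsilon h$. Here $\epsilon=c_nm^{-12}/(\ell\log\ell)$ and $\ell\le C_n|\Omega|^{2/5}$. By \eqref{eq:tall} we arrive at
$$
m^{82}\ge c_n|\Omega|^{1/10}/\log\ell ,
$$
and hence $m\ge c_n|\Omega|^{1/1000}$. This completes the proof of Theorem \ref{main}.
\end{proof}

\section{Two extensions}

\subsection{Bounds that include the first Heisenberg group}

We keep the normalization $\lambda_j^D=1$. In this subsection only exact solutions are needed.

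\begin{proof}[Proof of Theorem \ref{alln}]
(1) If $W\ge2^{n+1}(n+2)(j+1)$, then $\lambda^N_{j+1}<1/2$ by Lemma \ref{volume}(2). So we may assume that $W\le C_nj$. Proposition \ref{states} then applies with $\theta=c_n$. In the level $k=0$, $E=1$ it gives a state for which the functions in \eqref{eq:sum} satisfy
$$
\sum_iq[v_i]\le-\frac\delta2\,\nu|\Omega|,\qquad\sum_i\|v_i\|^2_{S^1(\Omega)}\le2\nu|\Omega|,\qquad\delta=c_nj^{-1/n}\le1 .
$$
Thus there is a one-dimensional space of solutions $v$ of $Lv=v$ on which $q[v]\le-\frac\delta4\|v\|^2_{S^1(\Omega)}$. By \eqref{eq:deform} with $\beta=\delta/16$, the function $u=\phi-\beta\tilde\phi+v$, $\phi\in\mathcal D$, satisfies
$$
q[u]\le-\beta\big(\|\phi\|_*^2+\|v\|^2_{S^1(\Omega)}\big).
$$
In particular, these $u$ form a space of dimension $N+1$.

If $r=c_n/W$ with $c_n$ small, then $\Tr\chi\one_{[1-r,1+r]}(L)\chi\le1/2$ by \eqref{eq:weyl}. Hence \eqref{eq:offshell} gives $\|\phi\|^2\le6r^{-2}\|\phi\|_*^2\le C_nj^2\|\phi\|_*^2$. It follows that $q[u]\le-c_nj^{-2-1/n}\|u\|^2_{L_2(\Omega)}$, and the variational principle proves (1).

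(2) Let $\Omega^0\subset\{|t|\le T\}$ be the given domain and $\rho^0$ the length of its vertical sections. The normalized domain $\Omega$ is its dilate by $R=\lambda_j^D(\Omega^0)^{1/2}$. In the rest of the proof, constants may depend on $\Omega^0$. Since $m\ge1$, we may assume that $R$ is large.

Fix $\xi\ne0$ with $\int\rho^0(z)\cos(\xi\cdot z)\,dz\ge|\Omega^0|/2$ and put $F(z)=\frac12(1+\cos(\xi\cdot z/R))$. We use all levels with $E=1$ and $2k+n\le R/(2|\xi|)$, so that $\tau_k=1/(4(2k+n))$ and $\nu_k\ge c/(2k+n)$. The state $\gamma_k=P_kFP_k$ has density
$$
a_k=\tfrac12\nu_k\big(1+b_k\cos(\xi\cdot z/R)\big),\qquad b_k=\int\kappa_k(y)\cos(\xi\cdot y/R)\,dy\ge\tfrac34 ,
$$
where we used that $\kappa_k$ is even and has second moment $2(2k+n)^2$. Therefore
$$
-\sum_k\int\rho\,\Delta a_k\ge cR^{2n}\sum_k\nu_k\ge cR^{2n}\log R .
$$
Let $V(f_k)_k=\sum_ke^{i\tau_kt}\gamma_k^{1/2}f_k$. The $\tau_k$ are $cR^{-2}$-separated. Majorizing $\one_{\{|t|\le TR^2\}}$ by a Gaussian and using the Schur test, we get for all coefficients $\alpha_k$
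$$
\int_{|t|\le TR^2}\Big|\sum_k\alpha_ke^{i\tau_kt}\Big|^2dt\le CR^2\sum_{k,l}|\alpha_k||\alpha_l|e^{-T^2R^4(\tau_k-\tau_l)^2/4}\le CR^2\sum_k|\alpha_k|^2 .
$$
Thus $\|V\|^2_{\mathcal K\to L_2(\Omega)}\le CR^2$, and Lemma \ref{count} gives $m\ge cR^{2n-2}\log R$. Finally, $j\le CR^{2n+2}$ by Lemma \ref{volume}(1).
\end{proof}

\subsection{The Euclidean Laplacian}\label{sec:eucl}

For a domain $\Omega\subset\R^d$ we define $m_j(\Omega)$ as before, in terms of the eigenvalues of $-\Delta$.

\begin{theorem}\label{eucl}
Let $d\ge6$ and let $\Omega\subset\R^d$ be a domain of finite measure such that the embedding $H^1(\Omega)\subset L_2(\Omega)$ is compact. Then for all $j\in\N$,
$$
m_j(\Omega)\ge c\,d^{-C}\max\big\{j,(e/2)^d\big\}^{1-5/d}.
$$
\end{theorem}

Together with the bound $m_j\ge1$ of \cite{Fi1}, this proves \cite[Conjecture 1.5]{Fi2}, with any exponential rate less than $\log(e/2)$. It also shows that $\lambda^N_{j+d}<\lambda_j^D$ for all domains and all $j$ once $d$ is large enough.

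\begin{proof}
We normalize $\lambda_j^D=1$, define $N$, $m$ and $q$ as before, and put
$$
n=d/2,\qquad\rho=\chi,\qquad w=(4\pi)^{-n}/\Gamma(n+1),\qquad W=w|\Omega| .
$$
Lemma \ref{count} holds for $L=-\Delta$ with the same proof. The Dirichlet eigenfunctions satisfy
$$
\sum_{i\le N}|\phi_i|^2\le e^n\,G_{n/2}^2*\chi\le C\sqrt n\,w\min\{1,2^n\rho_{n/2}\}.
$$
So \eqref{eq:thick} and Lemma \ref{volume}(3) remain valid. The Faber--Krahn inequality gives $W\ge(j_{n-1,1}/2)^d/\Gamma(n+1)^2\ge cd^{-1}(e/2)^d$, since the first zero $j_{n-1,1}$ of the Bessel function $J_{n-1}$ exceeds $n-1$. It therefore suffices to prove $m\ge cd^{-C}W^{1-5/d}$. By Kr\"oger's bound $N+m\ge2W/(d+2)$ \cite{Kr}, we may assume that $N\ge W/(d+2)$. Then $\theta=cd^{-3/2}$.

Let $\mathcal K=L_2(\mathbb S^{d-1})$ with the normalized surface measure, let $\nu=nw$ and
$$
(\mathcal Ef)(z)=\sqrt\nu\int f(\xi)e^{i\xi\cdot z}\,d\xi .
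$$
Then $\mathcal E\mathcal E^*=(2\pi)^{-1}\int_\R e^{is(-\Delta-1)}ds$ is the spectral density of $-\Delta$ at energy $1$. The kernel of the propagator has modulus $(4\pi|s|)^{-n}$. Hence, for $0\le F\in L_1\cap L_\infty$,
\begin{equation}\label{eq:disp}
\|\mathcal E^*F\mathcal E\|\le\frac1{2\pi}\int_\R\min\Big\{\|F\|_\infty,\frac{\|F\|_1}{(4\pi|s|)^{n}}\Big\}\,ds\le C\|F\|_1^{1/n}\|F\|_\infty^{1-1/n}.
\end{equation}

Let $Q$ be the projection in $\mathcal K$ onto the span of the functions $e^{-i\xi\cdot z_i}$, with $z_i$ from Lemma \ref{volume}(3). The function $b(z)=(\mathcal EQ\mathcal E^*)(z,z)$ is at least $\nu\cos^2(1/2)\ge\nu/4$ on $\omega_1$. By \eqref{eq:disp},
$$
\int\rho_\sigma b=\Tr Q\mathcal E^*\rho_\sigma\mathcal E\le CM|\Omega|(4\pi\sigma)^{1-n}.
$$
This equals $\nu\theta|\Omega|/8$ for some $\sigma\le Cd^CW^{2/(d-2)}$. Define $0\le\gamma\le1$ as in the proof of Proposition \ref{states}, with $T_y$ the multiplication by $e^{-i\xi\cdot y}$, and let $V=\mathcal E\gamma^{1/2}$. As in \eqref{eq:sum} and \eqref{eq:heat},
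$$
-\sum_iq[Ve_i]=\frac1{2\sigma}\int(\rho-\rho_\sigma)\,b\ge\frac{\nu\theta|\Omega|}{16\sigma}.
$$
On the other hand, $\|V\|^2_{\mathcal K\to L_2(\Omega)}\le C|\Omega|^{2/d}\le CdW^{2/d}$ by \eqref{eq:disp}. Lemma \ref{count} gives
$$
m\ge cd^{-C}W^{1-2/d-2/(d-2)},
$$
and $2/(d-2)\le3/d$ for $d\ge6$.
\end{proof}

\end{document}
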